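\documentclass[leqno,11pt,oneside]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{ddef}[teo]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\dd}{\textup{d}}
\newcommand{\Car}{\mathrm{C}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Diff}{\mathrm{Diff}}

\begin{document}

\title[Algebraicity of foliations with Darboux first integrals]{On the algebraicity of germs of foliations with Darboux first integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32S65, 34M35, 12H25, 13J05}
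\keywords{Holomorphic foliation, algebraization, closed meromorphic 1-form, Cartier operator}

\begin{abstract}
We prove that a germ of foliation at $(\C^2,0)$ with a Darboux first integral need not be algebraizable, even formally, and we give examples in closed form. Under a non-degeneracy hypothesis, we determine exactly which of these germs are algebraizable. The obstruction is arithmetic. Over the reals, it also rules out $C^\infty$ equivalence to an algebraic foliation.
\end{abstract}

\maketitle

\section{Introduction}

Let $\varphi$ be a germ of meromorphic function at $0\in\C^2$. By a theorem of Y. Genzmer and R. Mol \cite{GM}, $\varphi$ is an algebraic function in suitable analytic coordinates. The foliation by its levels is therefore \emph{algebraizable}: after a change of coordinates in $\Diff(\C^2,0)$, it is defined by a $1$-form whose coefficients are algebraic power series. Equivalently, it is the germ at a point of a foliation on a smooth algebraic surface. If formal changes of coordinates are allowed, we speak of \emph{formally algebraizable} germs.

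The next class of integrable foliations consists of those with a \emph{Darboux first integral}
\begin{equation}\label{eq-darboux}
H=e^{\varphi_0}\varphi_1^{\mu_1}\cdots\varphi_r^{\mu_r},
\end{equation}
where the $\varphi_a$ are meromorphic germs and $\mu_a\in\C$. They are the foliations defined by closed meromorphic $1$-forms $\theta=\dd H/H$, and they include the multiform functions of D. Cerveau and J.-F. Mattei \cite{CM}. We show that algebraization fails in this class, and we identify the cause.

The \emph{critical curve} $Z$ of $\theta$ is the union of the branches along which the coefficients of $\theta$ vanish. The function $H$ is constant on each of them. We say that $\theta$ is \emph{split} if the factorization \eqref{eq-darboux} can be chosen so that each $\varphi_a$ is constant on each branch of $Z$, the constant being finite, and non-zero for $a\geq1$. Our main result is the following.

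\begin{maintheorem}\label{thA}
Let $\F$ be a germ of foliation at $(\C^2,0)$ defined by a non-degenerate closed meromorphic $1$-form $\theta$. The following are equivalent:
\begin{enumerate}
\item $\F$ is formally algebraizable;
\item $\theta$ is split;
\item $\Psi^*\theta$ is a rational $1$-form for some $\Psi\in\Diff(\C^2,0)$.
\end{enumerate}
\end{maintheorem}

Non-degeneracy (Definition \ref{def-visible}) asks that the irrationality of the residues can be seen at some points after blow-ups. It holds, for instance, as soon as one singular point in the reduction of $\F$ has a transcendental quotient of eigenvalues, and it always holds for $\theta=\dd\varphi$. It is used only for $(1)\Rightarrow(2)$, and we do not know whether it can be removed. This implication is the substance of the theorem. In $(1)$, nothing is assumed about the algebraic model: its degree is arbitrary, and its local closed $1$-form may be transcendental.

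The obstruction can be read off from simple formulas.

\begin{maintheorem}\label{thB}
Set $\rho=(1-y^2/x^2)^2$. For $\lambda\in\C\setminus\{-1\}$, the foliation by the levels of
\[H_\lambda=(1-\rho+2\rho e^{x})^{\lambda}\,(1-\rho+2\rho e^{-\lambda x})\]
is algebraizable if $\lambda\in\Q$, and is not formally algebraizable if $\lambda\notin\Q$. The foliation by the levels of
\[H_\infty=(1-\rho+2\rho e^{x})\,e^{(1-x)\rho}\]
is defined by a $1$-form with coefficients in $\Z[x,y,e^x]$, and is not formally algebraizable.
\end{maintheorem}

Thus the theorem of \cite{GM} depends in an essential way on the rationality of the exponents.

The phenomenon already occurs for \emph{simple dicritical} germs. These become regular after one blow-up, and transverse to the exceptional line $E$ except for a quadratic tangency at one point $q$. For a rational $1$-form $\eta$ on $E$ and a field automorphism $\sigma\in\Aut(\C)$, let $\eta^\sigma$ be the $1$-form with at most simple poles whose residue at each point is the image under $\sigma$ of that of $\eta$.

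\begin{maintheorem}\label{thC}
Let $\F$ be a simple dicritical germ defined by a closed meromorphic $1$-form $\theta$. Suppose that the restriction $\theta_E$ of $\theta$ to $E$ has a simple zero at $q$, and that $\theta_E^\sigma(q)\neq0$ for some $\sigma$. Then $\F$ is algebraizable, or formally algebraizable, if and only if $\theta_E$ has at most three distinct zeros.
\end{maintheorem}

For example, the germ whose first integral restricts to $te^{-t^n/n}$ on $E$, with tangency at $t=1$, is algebraizable if and only if $n\leq3$. The case $n=1$ is Suzuki's foliation \cite{Suzuki}.

The proof of $(1)\Rightarrow(2)$ has two ingredients. The first is an integrality property. Suppose that a formal closed $1$-form defines an algebraic foliation. For any fixed $M$ and suitable large primes $p$, we show that the form is $p$-integral up to order $Mp$, although its primitive is not. We prove this at one point of a blow-up and then descend to the origin. The second ingredient is the Cartier operator. Applied to the reduction of $\theta$ modulo $p$, it yields a $1$-form whose residues are the $p$-th roots of those of $\theta$, and which still restricts to zero on $Z$. Chebotarev's theorem carries this information back to characteristic zero, where it says that $\theta$ is split.

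Two tools in this argument have precedents. Closed $1$-forms built from the $p$-th power of a vector field appear in \cite{CLLPT}, and their Cartier transforms are studied in \cite{MP}. The $p$-adic size of separatrices is studied in \cite{Druel}. The easier implication $(2)\Rightarrow(3)$ follows the plan of \cite{CM,GM}, which is to approximate while preserving the critical curve and then trivialize the deformation. We first make that curve algebraic, so that the approximation problem becomes linear.

Let us place these results within the algebraization problem for foliations. Y. Genzmer and L. Teyssier \cite{GT} proved that non-algebraizable germs exist, by a Baire type argument. G. Casale \cite{Casale} then posed two problems: to exhibit such a germ, and to identify the algebraizable ones. He showed that simple dicritical germs with a meromorphic first integral are algebraizable. G. Calsamiglia and P. Sad \cite{CS} extended this to all germs with a meromorphic first integral that are regular after one blow-up, and showed that polynomial models may fail to exist without the first integral. V. Ram\'irez \cite{Ramirez} gave a concrete non-algebraizable germ, whose formal invariants generate a field of infinite transcendence degree. These negative results all rest on the presence of infinitely many independent moduli, so they say nothing about a germ given by a finite formula. To our knowledge, Theorem \ref{thB} gives the first examples with an elementary first integral, and the first with rational Taylor coefficients. Theorems \ref{thA} and \ref{thC} solve Casale's second problem for the germs they cover.

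\section{Closed $1$-forms, conjugate residues}\label{sec-closed}

Write $\OO=\C\{x,y\}$. Let $\theta\neq0$ be a germ of closed meromorphic $1$-form, with poles of order $n_j+1$ along the irreducible curves $f_j=0$, $j=1,\dots,k$. By \cite{CM},
\begin{equation}\label{eq-theta}
\theta=\sum_{j=1}^k\lambda_j\frac{\dd f_j}{f_j}+\dd\Big(\frac gf\Big),\qquad f=f_1^{n_1}\cdots f_k^{n_k},
\end{equation}
with $\lambda_j\in\C$ and $g\in\OO$. Let $h_i=0$ be the branches of $Z$, let $\gamma_i$ be their normalizations, and let $\ell_i$ be the order of $\theta$ along $h_i=0$. Setting $h=\prod h_i^{\ell_i}$ and $f_\circ=f_1\cdots f_k$, we have
\begin{equation}\label{eq-omega}
\theta=\frac{h}{ff_\circ}\,\omega,
\end{equation}
where $\omega$ is holomorphic with coprime coefficients. Since $\theta$ is closed, the curves $f_j=0$ and $h_i=0$ are invariant by the foliation $\F$ it defines.

For $\sigma\in\Aut(\C)$, the \emph{conjugate} of $\theta$ is the logarithmic form
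\[\theta^\sigma=\sum_j\sigma(\lambda_j)\frac{\dd f_j}{f_j}.\]
It is well defined modulo $\dd\OO$. We say that a $1$-form $\alpha$ is \emph{trivial along $Z$} if there is a single $u\in\OO$ such that $\gamma_i^*\alpha=\gamma_i^*\dd u$ for all $i$.

Let $\boldsymbol\lambda=(\lambda_1,\dots,\lambda_k)$, and let $\Lambda\subset\C^k$ be the span of all the vectors $\sigma(\boldsymbol\lambda)$. Its reduced echelon basis is fixed by $\Aut(\C)$, so $\Lambda$ is the smallest subspace defined over $\Q$ that contains $\boldsymbol\lambda$. A basis of $\Lambda$ in $\Z^k$ gives Laurent monomials $m_1,\dots,m_r$ in the $f_j$, and numbers $\mu_a$ linearly independent over $\Q$, such that
\begin{equation}\label{eq-basis}
\theta=\sum_a\mu_a\frac{\dd m_a}{m_a}+\dd\Big(\frac gf\Big),\qquad \theta^\sigma=\sum_a\sigma(\mu_a)\frac{\dd m_a}{m_a}.
\end{equation}

For $\Theta=\sum a_e\otimes b_e\in\C\otimes_\Q\C$, put $\Theta(\sigma)=\sum\sigma(a_e)b_e$. This is multiplicative in $\Theta$. If $\Theta(\sigma)=0$ for all $\sigma$, then $\Theta=0$. Indeed, we may take the $a_e$ independent over $\Q$, and then the conjugates of the vector $(a_e)$ span the whole space.

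\begin{lem}\label{lem-split}
The form $\theta$ is split if and only if every $\theta^\sigma$ is trivial along $Z$. In that case we can take $f\varphi_0\in\OO$ and, for $a\geq1$, $\varphi_a$ equal to $m_a$ times a unit.
\end{lem}

\begin{proof}
If \eqref{eq-darboux} is a splitting, then $\sum_{a\geq1}\sigma(\mu_a)\dd\varphi_a/\varphi_a$ restricts to zero on $Z$. It has the same residues as $\theta^\sigma$, so it differs from $\theta^\sigma$ by an element of $\dd\OO$.

Conversely, each $\dd m_a/m_a$ is a linear combination of the $\theta^\sigma$, so it agrees on $Z$ with some $\dd u_a$. Take $\varphi_a=m_ae^{-u_a}$ and $\varphi_0=g/f+\sum\mu_au_a$. The $\varphi_a$ with $a\geq 1$ are constant on each branch of $Z$, and so is $\varphi_0$ because $\gamma_i^*\theta=0$.
\end{proof}

Let $\pi$ be a finite, possibly empty, composition of blow-ups over the origin, and let $q$ be a point on a component $E$ of the exceptional divisor. Suppose that $\pi^*\theta$ is holomorphic at $q$. Its residues along the curves through $q$ vanish, so each $m_a\circ\pi$ is a unit at $q$, by the independence of the $\mu_a$. By \eqref{eq-basis}, $\pi^*\theta$ restricts to a rational form $\theta_E$ on $E$. Moreover $\pi^*\theta^\sigma$ is holomorphic at $q$ and restricts to the form $\theta_E^\sigma$ of the Introduction.

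\begin{ddef}\label{def-visible}
An automorphism $\sigma\in\Aut(\C)$ is \emph{visible} if, for some $\pi$ and some $q\in\pi^{-1}(0)$, one of the following holds:
\begin{enumerate}
\item[(a)] $q$ is a singular point of $\pi^*\F$ with eigenvalues $1$ and $\kappa$, and $\sigma(\kappa)\neq\kappa$;
\item[(b)] $\pi^*\theta$ is holomorphic and non-zero at $q$, and $q$ lies on a component $E$ of the exceptional divisor for which $\theta_E(q)=0$ and $\theta_E^\sigma(q)\neq0$.
\end{enumerate}
The form $\theta$ is \emph{non-degenerate} if $\Lambda$ is spanned by the vectors $\sigma(\boldsymbol\lambda)$ with $\sigma$ visible, to which we add $\boldsymbol\lambda$ itself when all poles of $\theta$ are simple.
\end{ddef}

\begin{lem}
The form $\theta$ is non-degenerate in each of the following cases:
\begin{enumerate}
\item $\theta=\dd\varphi$ or $\theta=\dd\varphi/\varphi$, with $\varphi$ meromorphic;
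\item some singular point of some $\pi^*\F$ has a transcendental quotient of eigenvalues $\kappa$;
\item all poles of $\theta$ are simple, and the quotients of eigenvalues at the singular points of some $\pi^*\F$ generate a field containing all $\lambda_i/\lambda_j$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), $\Lambda=0$ or $\Lambda=\C\boldsymbol\lambda$. In (3), an automorphism that is not visible preserves the line $\C\boldsymbol\lambda$. In (2), let $(c_j)$ be a linear form vanishing on $\sigma(\boldsymbol\lambda)$ whenever $\sigma(\kappa)\neq\kappa$. Then $(\sum\lambda_j\otimes c_j)(\kappa\otimes1-1\otimes\kappa)=0$. The second factor is not a zero divisor, because $\C\otimes_\Q\C$ is a free module over the domain $\Q(\kappa)\otimes_\Q\Q(\kappa)$. Hence $(c_j)$ vanishes on $\Lambda$.
\end{proof}

\section{Tame series, integrality of closed $1$-forms}\label{sec-tame}

In this section $K\subset\C$ is a countable algebraically closed field. For a prime $p$, we denote by $W$ the ring of Witt vectors of $\Fp$ and by $L$ its fraction field. Thus $W$ is a complete discrete valuation ring with uniformizer $p$ and residue field $\Fp$. For a sequence of primes $p_n$ we write $W_n$ and $L_n$.

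\begin{lem}\label{lem-places}
Let $\Theta=\sum a_e\otimes b_e\in K\otimes_\Q K$ be non-zero. There are primes $p_n\to\infty$ and embeddings $K\hookrightarrow\overline{L}_n$ such that each element of $K$ lies in $W_n$ for large $n$, and $\sum a_eb_e^{p_n}$ is a unit of $W_n$ for all $n$.
\end{lem}

\begin{proof}
Exhaust $K$ by finitely generated rings containing the $a_e$ and $b_e$. It suffices to find, for each such ring $A$, an arbitrarily large prime $p$ and an embedding $A\hookrightarrow W$ for which $\sum a_eb_e^p$ is a unit. The embedding then extends to $K\hookrightarrow\overline L$, since $L$ has uncountable transcendence degree. After inverting an element, we may assume that $A$ is \'etale over a polynomial ring $\Z[z_1,\dots,z_d]$.

Let $U$ be the $\Q$-span of the $a_e$ and $b_e$. By Noether normalization, $A\otimes\Q$ is finite over a polynomial ring $\Q[\zeta_1,\dots,\zeta_d]$. The norms of the non-zero elements of $U$ are non-zero polynomials of bounded degree. Specialize the $\zeta_i$ to algebraic numbers, each of large degree over the field generated by the previous ones. None of these norms vanishes there. We obtain a homomorphism from $A\otimes\Q$ to a Galois number field $K_0$ which is injective on $U$.

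The image of $\Theta$ in $K_0\otimes_\Q K_0$ is therefore non-zero, so $\sum a_e\,\varsigma(b_e)\neq0$ in $K_0$ for some $\varsigma\in\mathrm{Gal}(K_0/\Q)$. By Chebotarev's theorem, $\varsigma$ is the Frobenius element of infinitely many primes of $K_0$. Reducing modulo a large one gives a homomorphism $A\to\Fp$ under which $\sum a_eb_e^p\neq0$. Lift the images of the $z_i$ to elements of $W$ algebraically independent over $\Q$. By Hensel's lemma this lift extends to $A\to W$. The extension is injective, because $A$ is a domain algebraic over $\Z[z_1,\dots,z_d]$.
\end{proof}

Fix such a sequence of embeddings. \emph{Integral} will mean ``with coefficients in $W_n$''. Each non-zero element of $K$ is a unit of $W_n$ for large $n$.

\begin{ddef}
A formal power series over $K$ is \emph{tame} if, for every $M$ and all $n$ large enough in terms of $M$, its terms of degree at most $Mp_n$ are integral.
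\end{ddef}

Tame series form a $K$-algebra. They are stable under derivation, composition, inversion of units and exact division by a variable. By Eisenstein's theorem, the coefficients of an algebraic power series lie in a finitely generated ring. Such a series, if defined over $K$, is therefore integral for large $n$.

Moreover, \emph{a series $\gamma\in K[[s]]$ which is a root of a non-zero polynomial $P$ with tame coefficients is tame}. To see this, take $P$ of minimal degree and let $c$ be the order of $P'(\gamma)$. Write $\gamma=\gamma_0+s^{c+1}\delta$ with $\gamma_0$ a polynomial. Dividing the Taylor expansion of $P$ at $\gamma_0$ by $s^{c+1}P'(\gamma_0)$ gives $\delta=b+sP_1(\delta)$, where $b$ and the coefficients of the polynomial $P_1$ are tame. The assertion follows by iteration.

Let $\mathcal T$ be the ring of tame series in $(\xi,y)$, with $y$ inverted. Setting $\xi=x/y$, we view its elements as formal sums of monomials $x^iy^j$. The coefficient of each $y^j$ is then a tame series in $x$, and the elements of $\mathcal T\cap K[[x,y]]$ are tame in $(x,y)$.

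The next lemma shows that tameness descends through a blow-up.

\begin{lem}\label{lem-descent}
Let $\psi=a/b$, with $a,b\in K[[x,y]]$ non-zero and coprime. Suppose that $\psi(x,xt)$ is a quotient of tame series in $(x,t)$. Then $\psi$ is a quotient of tame series. Moreover, in any linear coordinates for which $x=0$ is not tangent to $ab=0$, we have $\psi\in\mathcal T$, and the Weierstrass polynomials and Puiseux parametrizations of the branches of $ab=0$ are tame.
\end{lem}

\begin{proof}
Let $b_0$ be the initial form of $b$, and let $d=\mathrm{ord}\,a-\mathrm{ord}\,b$. Expand
\[\psi=\sum_{i\geq0}N_i/b_0^{i+1},\]
where $N_i$ is a homogeneous polynomial and the $i$-th term has degree $d+i$. We claim that, for every $M$ and large $n$, the $N_i$ with $i\leq Mp_n$ are integral.

Put $R_i=N_i(1,t)/b_0(1,t)^{i+1}$, so that $\psi(x,xt)=\sum R_i(t)x^{d+i}$. For a large fixed integer $c$, the substitution $x=t^cz$ turns the tame denominator of $\psi(x,xt)$ into a monomial times a tame unit. Hence $\sum t^{c(d+i)}R_i(t)z^{d+i}$ is a Laurent monomial times a tame series in $(t,z)$. So, for any $M'$ and large $n$, the Laurent series of all the $R_i$ with $i\leq Mp_n$ are integral up to degree $M'p_n$. Since $\deg N_i$ grows linearly in $i$, multiplying by $b_0(1,t)^{i+1}$ proves the claim.

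The claim is unaffected by linear changes of coordinates, so we now assume that $x=0$ is not tangent to $ab=0$. The claim shows that $\psi(\xi y,y)$ is $y^d$ times a tame unit. Thus $\psi$ and $\partial_y\psi/\psi$ belong to $\mathcal T$. Write $\psi=uP_a/P_b$, with $u$ a unit and $P_a,P_b$ Weierstrass polynomials in $y$. The part of $\partial_y\psi/\psi$ with negative powers of $y$ is the expansion at $y=\infty$ of the rational function $\partial_y\log(P_a/P_b)$. Its coefficients lie in the fraction field $\mathcal K$ of the tame series in $x$. They satisfy a linear recurrence over $K((x))$, hence over $\mathcal K$, so this rational function lies in $\mathcal K(y)$.

Its poles are the Puiseux roots of $P_aP_b$. They are algebraic over $\mathcal K$, hence tame, and so all monic factors of $P_aP_b$ in $K[[x]][y]$ are tame. Finally $u=\psi P_b/P_a$ lies in $\mathcal T\cap K[[x,y]]$, so it is tame too.
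\end{proof}

We now prove integrality at the two kinds of points in Definition \ref{def-visible}, starting with (a).

\begin{prop}\label{prop-saddle}
Let $v$ be a formal vector field over $K$, integral for large $n$, which vanishes at the origin with eigenvalues $1$ and $\kappa$. Suppose that $\kappa-\kappa^{p_n}$ is a unit of $W_n$ for large $n$. Then the coefficients of any formal closed meromorphic $1$-form over $K$ that annihilates $v$ are quotients of tame series.
\end{prop}

\begin{proof}
The reduction of $\kappa$ is not in the prime field, so for all integers $i,j$
\begin{equation}\label{eq-div}
|i+j\kappa|=\max(|i|,|j|)
\end{equation}
in the $p_n$-adic absolute value. Diagonalize the linear part of $v$. The recursions giving its two formal separatrices only require division by the units $i-\kappa$ and $i\kappa-1$, so the separatrices are integral. After an integral change of coordinates and division by an integral unit,
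\[v=t\partial_t+(\kappa+a)w\partial_w,\qquad a(0)=0,\]
with $a$ integral. The closed form $\theta_0=\kappa\,\dd t/t-\dd w/w+\dd u$, where $u=\sum u_{ij}t^iw^j$, annihilates $v$ if and only if
\[\sum(i+j\kappa)u_{ij}t^iw^j=a\,(1-w\partial_wu).\]
This determines the $u_{ij}$ with $i+j>0$ recursively. By \eqref{eq-div} and induction, all $iu_{ij}$ and $ju_{ij}$ are integral. Hence $\dd u$ is integral.

Any other closed form annihilating $v$ is $R\theta_0$ with $v(R)=0$. The initial homogeneous part of $R$ is killed by $t\partial_t+\kappa w\partial_w$, so it is a constant $c$, as $\kappa\notin\Q$. The same argument applied to $R-c$ gives $R=c$.
\end{proof}

For points of type (b) we need the Cartier operator. For a closed formal $1$-form over $\Fp$,
\begin{equation}\label{eq-alpha}
\alpha=\sum t^iw^j\Big(a_{ij}\frac{\dd t}t+b_{ij}\frac{\dd w}w\Big),
\end{equation}
the form $\Car\alpha$ is obtained by replacing $a_{ij}$ and $b_{ij}$ with $a_{pi,pj}^{1/p}$ and $b_{pi,pj}^{1/p}$. The same definition applies to Laurent series in one variable. For any function $Q$ and derivation $v$, we have (see \cite{Cartier} or \cite[\S7]{Katz})
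\begin{gather}
\Car(Q^p\alpha)=Q\,\Car\alpha,\qquad \Car(\dd Q/Q)=\dd Q/Q,\qquad \Car(Q^{p-1}\dd Q)=\dd Q,\label{eq-cartier1}\\
\big((\Car\alpha)(v)\big)^p=\alpha(v^p)-v^{p-1}(\alpha(v)).\label{eq-cartier2}
\end{gather}
The following statement concerns a single prime. It says that integrality spreads from a curve tangent to the foliation to a neighborhood of the point of tangency.

\begin{prop}\label{prop-tangency}
Let $m\geq2$ and $M\geq1$ be integers, and let $p>m^{2M+1}M$ be prime. Let $v=\partial_t+A\partial_w$, where $A\in W[[t,w]]$ and $A(t,0)$ is $t^{m-1}$ times a unit of $W[[t]]$. Let $F$ be a formal first integral of $v$ over an extension of $L$, with $F(0)=0$, and put $\phi(t)=F(t,0)$. Suppose that $\phi'\in W[[t]]$ and that the coefficient of $t^{p-1}$ in $\phi'$ is a unit. Then $\dd F$ is integral up to degree $Mp$.
\end{prop}

\begin{proof}
Put $\mm=(t,w)$ and $N=m^{2M+1}Mp$, so that $N<p^2$. For a series $a$,
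\[\mathcal P(a)=\sum_{j\geq0}\frac{(-t)^j}{j!}v^j(a)\]
is the first integral of $v$ which equals $a$ on $t=0$.

\smallskip
\emph{Step 1. The series $v^p(w)$ is a unit of $W[[t,w]]$.}
Let $F_1=\mathcal P(w)$ and $\phi_1=F_1(t,0)$. Since $\phi_1'=-A(t,0)\,\partial_wF_1(t,0)$, the series $\phi_1$ has order $m$ and its leading coefficient is a unit. Every first integral is a series in $F_1$, so $\phi=\sum c_j\phi_1^j$.

Suppose that $v^p(w)(0)\in pW$. Then $\phi_1$ is integral up to degree $p$. As $\phi$ is integral up to degree $p-1$, induction gives $c_j\in W$ for $jm<p$. Since $m$ does not divide $p$, only these $c_j$ contribute to the coefficient of $t^p$ in $\phi$, which is thus integral. This contradicts the hypothesis on $\phi'$.

\smallskip
\emph{Step 2. There is a first integral $F_2\in L[[t,w]]$, with $F_2(0)=0$, such that $\dd F_2$ is integral modulo $\mm^N$ and the coefficients of $\dd w$ and of $t^{p-1}\dd t$ in $\dd F_2$ are units.}

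We first work modulo $p$. By Step 1, the commuting derivations $v$ and $v^p$ form a frame. For $a,Q\in\Fp[[t,w]]$, define a $1$-form $\alpha=\alpha_{a,Q}$ by
\[\alpha(v)=a,\qquad \alpha(v^p)=v^{p-1}(a)+Q^p.\]
It is closed, since $\dd\alpha(v,v^p)=v(\alpha(v^p))-v^p(\alpha(v))=0$. Put $\beta=\Car\alpha_{0,1}$. Then $\Car\alpha=\Car\alpha_{a,0}+Q\beta$, and $\beta(v)=1$ by \eqref{eq-cartier2}. Since $v(0)=\partial_t$, the $\dd t$-component of $\beta$ equals $1$ at the origin. The equation $\dd(\Car\alpha)=0$ therefore has the shape
\[\partial_wQ=b_1\partial_tQ+b_2Q+b_3,\qquad b_1,b_2,b_3\in\Fp[[t,w]].\]
By recursion on the powers of $w$, we can solve it modulo $w^{p-1}$ with $Q(t,0)=1$. Fix this $Q$ and expand $\alpha$ as in \eqref{eq-alpha}.

For $0<i+j\leq N$, let $(i',j')=(i/p,j/p)$ if $p$ divides both $i$ and $j$, and $(i',j')=(i,j)$ otherwise. Then $(i',j')\not\equiv(0,0)$ modulo $p$, and $i'b_{ij}=j'a_{ij}$. In the first case this follows from the choice of $Q$, and in the second from $\dd\alpha=0$. So the corresponding term of $\alpha$ is a multiple of $t^iw^j(i'\dd t/t+j'\dd w/w)$, a form which is closed over $\Z$. Consequently $\alpha$, taken modulo $\mm^N$, lifts to the $W$-module $\mathcal Z$ of closed $1$-forms whose coefficients are polynomials over $W$ of degree less than $N$.

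Since $a$ is arbitrary, contraction with $v$ is a map $\mathcal Z\to W[[t,w]]/\mm^N$ that is onto modulo $p$. It is therefore onto, by Nakayama's lemma. Now take $a=0$ and let $\alpha_0\in\mathcal Z$ be a lift of $\alpha_{0,Q}$. Its coefficient of $\dd w$ is a unit because $Q(0)=1$. Its coefficient of $t^{p-1}\dd t$ is a unit because $\Car\alpha_{0,Q}=Q\beta$. Modulo $\mm^N$ the series $\alpha_0(v)$ is divisible by $p$, so there is $\alpha_1\in\mathcal Z$ with $(\alpha_0-p\alpha_1)(v)\in\mm^N$. Let $F_3$ be the primitive of $\alpha_0-p\alpha_1$ vanishing at $0$. Then $F_2=\mathcal P(F_3)$ is congruent to $F_3$ modulo $\mm^{N+1}$ and has the required properties.

\smallskip
\emph{Step 3. Differentiating a function of $F_2$ gains a factor $p$.}
Let $\phi_2=F_2(t,0)$. For $e\leq N$, say that $S\in L[[z]]$ has \emph{level} $e$ if $S\circ\phi_2$ is integral modulo $t^e$. We claim:
\begin{enumerate}
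\item[(i)] if $S$ has level $e$, then $S'$ has level $e-m$;
\item[(ii)] if $S$ has level $mip\leq N$, for an integer $i\geq1$, then $S'/p$ has level $ip$.
\end{enumerate}
Since $\phi_2'=-A(t,0)\,\partial_wF_2(t,0)$, there is $\varepsilon\in W[t]$, with $\varepsilon(0)$ a unit, such that $\phi_2'/t^{m-1}\equiv\varepsilon$ modulo $t^N$. Let $\eta=t^{m-1}\varepsilon\,\dd t$, and let $D$ be the derivation of $W((t))$ with $\eta(D)=1$. If $S$ has level $e$ and $s\in W[t]$ is congruent to $S\circ\phi_2$ modulo $t^e$, then by induction on $j$
\begin{equation}\label{eq-level}
D^js\equiv S^{(j)}\circ\phi_2 \pmod{t^{e-mj}L[[t]]}.
\end{equation}
This gives (i).

For (ii), take $e=mip$ and $j=i(p-1)+1$. By \eqref{eq-level}, $D^js$ has no pole. Modulo $p$, formula \eqref{eq-cartier2} gives $D^p=\chi^pD$, where $\chi=(\Car\eta)(D)$. By Step 2, $\Car\eta$ does not vanish at $t=0$, so $\chi$ has a pole of order $m-1\geq1$. Now $D^js\equiv\chi^{ip}Ds$ modulo $p$. Hence the reduction of $Ds$ vanishes to order at least $ip$. Since $e-m\geq ip$, assertion (ii) follows from \eqref{eq-level} with $j=1$.

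\smallskip
\emph{Step 4. Conclusion.}
Write $F=G\circ F_2$. Then $G\in L[[z]]$, because $\phi=G\circ\phi_2$. Since $G'\circ\phi_2=\phi'/\phi_2'$, the series $G'$ has level $N$. Apply (ii) $2M$ times. We find that $G^{(j+1)}/p^j$ has level $N/m^j\geq mMp$ for $j\leq2M$. Continuing with (i) and evaluating at $t=0$, we get
\[G^{(j+1)}(0)\in p^{\min(j,2M)}W\qquad\text{for } 0\leq j\leq Mp.\]
Up to degree $Mp$, the series $F_2$ is the sum of an integral series and of $1/p$ times an integral series in $\mm^p$. So, in this range, $F_2^j$ has denominator at most $p^{\min(j,M)}$. Also $j!$ is a unit for $j\leq2M$, and has valuation at most $M$ for $j\leq Mp$. Therefore $G'\circ F_2=\sum G^{(j+1)}(0)F_2^j/j!$ is integral up to degree $Mp$, and so is $\dd F=(G'\circ F_2)\,\dd F_2$.
\end{proof}

\section{Proof of Theorem \ref{thA}}\label{sec-proof}

We begin with the obstruction, which does not require non-degeneracy.

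\begin{teo}\label{teo-obstruction}
Let $\F$ be defined by a closed meromorphic $1$-form $\theta$. If $\F$ is formally algebraizable, then $\theta^\sigma$ is trivial along $Z$ for every visible $\sigma$.
\end{teo}

\begin{proof}
Suppose that $\sigma$ is visible at $q\in\pi^{-1}(0)$ and that $\theta^\sigma$ is not trivial along $Z$. We use coordinates $(t,w)$ at $q$ coming from the standard charts. Thus $\pi$ is a composition of linear maps and of maps $(x,t)\mapsto(x,xt)$. In case (b), $E=\{w=0\}$ and $t$ is an affine coordinate on $E$.

By hypothesis, there are a formal automorphism $\Phi$ and a $1$-form $\omega_0$ with coprime algebraic coefficients such that $\Phi^*\theta=\psi\,\omega_0$, with $\psi$ formal meromorphic. Composing with a polynomial map, we may assume that $\Phi$ is tangent to the identity to high order. It then lifts to a formal automorphism at $q$ fixing the exceptional divisor pointwise, so (a) or (b) also holds for $\Phi^*\theta$. Every function vanishing to high enough order on the normalization of $Z$ comes from $\OO$. Hence triviality along $Z$ is the same condition for formal $u$ as for convergent $u$.

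We may thus replace $\theta$ by the formal form $\Phi^*\theta$, keeping the notation of Section \ref{sec-closed}. By \eqref{eq-omega}, $\psi$ equals $h/(ff_\circ)$ up to a unit. Choose linear coordinates such that $x=0$ is not tangent to $hf_\circ=0$. Take the $f_j$ to be Weierstrass polynomials in $y$, and the $\gamma_i$ to be Puiseux parametrizations. Dividing $g$ by $f$, we get
\begin{equation}\label{eq-formal}
\theta=\sum_j\lambda_j\frac{\dd f_j}{f_j}+\dd\Big(\frac{g_0}f\Big)+\dd u,
\end{equation}
where $u\in\C[[x,y]]$ and $g_0\in\C[[x]][y]$ has smaller degree than $f$.

\smallskip
\emph{Choice of the primes.}
Denote by $\langle\alpha\rangle_l$ the coefficient of $s^l\,\dd s/s$ in a $1$-form $\alpha$ in the variable $s$. By the remark on the normalization of $Z$, the non-triviality of $\theta^\sigma$ is detected by a finite linear form
\[\tau(\alpha)=\sum_i\sum_{l=0}^Mb_{il}\,\langle\gamma_i^*\alpha\rangle_l,\]
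which vanishes on $\dd\,\C[[x,y]]$ and satisfies $\tau(\theta^\sigma)\neq0$. Put $c_j=\tau(\dd f_j/f_j)$ and $T=\sum\lambda_j\otimes c_j$. Then $T(\sigma)\neq0$.

In case (a), put $B=\kappa\otimes1-1\otimes\kappa$. In case (b), write
\[\theta_E=\sum_e\nu_e\frac{\dd t}{t-t_e}+\dd R,\]
with $t_e\neq0$ and $R$ rational and regular at $0$, and put $B=\sum\nu_e\otimes t_e^{-1}$. In both cases visibility means that $B(\sigma)\neq0$. Hence $TB\neq0$.

Let $K\subset\C$ be a countable algebraically closed field over which all the objects above are defined. Apply Lemma \ref{lem-places} to $\Theta=TB$. For large $n$ and $p=p_n$, we obtain
\begin{equation}\label{eq-unit}
\sum_j\lambda_jc_j^p\not\equiv0\pmod p.
\end{equation}
At the same time, $\kappa-\kappa^p$ is a unit in case (a), and $\sum\nu_et_e^{-p}$ is a unit in case (b).

\smallskip
\emph{Tameness of the terms of \eqref{eq-formal}.}
At $q$, the foliation defined by $\pi^*\omega_0$ is generated by a vector field $v$ with algebraic coefficients. We claim that the coefficients of $\pi^*\theta$ at $q$ are quotients of tame series. In case (a), this is Proposition \ref{prop-saddle}.

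In case (b), $\pi^*\theta=\dd F$ with $\partial_wF(0)\neq0$, and we can take $v=\partial_t+A\partial_w$ with $A$ algebraic. The form $\theta_E=\phi'(t)\dd t$ has finite order $m-1\geq1$ at $0$, and $A(t,0)$ has the same order. For large $n$, the series $A$ and $\phi'$ are integral and $A(t,0)/t^{m-1}$ is a unit. The coefficient of $t^{p-1}$ in $\phi'$ is congruent to $-\sum\nu_et_e^{-p}$, so it is a unit. By Proposition \ref{prop-tangency}, $\dd F$ is tame.

It follows that $\psi\circ\pi$ is a quotient of tame series. Applying Lemma \ref{lem-descent} to each blow-up in turn, we find that $\psi$ is such a quotient. By the same lemma, $\psi\in\mathcal T$ and the $f_j$ and $\gamma_i$ are tame. So the coefficients of $\dd(g_0/f)+\dd u$ lie in $\mathcal T$.

Write $g_0/f=\sum_{l\geq1}a_l(x)y^{-l}$. The coefficient of $y^{-l-1}\dd y$ in $\dd(g_0/f)+\dd u$ is $-la_l$, so each $a_l$ is tame. Hence $g_0$ is tame. Finally, the coefficients of $\dd u$ lie in $\mathcal T\cap K[[x,y]]$, so $\dd u$ is tame.

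\smallskip
\emph{Reduction modulo $p$.}
Let $p=p_n>M$ be large, and set
\[\tau_p(\alpha)=\sum_i\sum_{l=0}^Mb_{il}^p\,\langle\gamma_i^*\alpha\rangle_{lp}.\]
Since $\gamma_i^*\theta=0$, we have $\tau_p(\theta)=0$. We evaluate $\tau_p$ on each term of \eqref{eq-formal}. Only coefficients of degree $O(p)$ are involved, so we may replace all tame series by integral truncations and reduce modulo $p$.

By \eqref{eq-cartier1}, $\tau_p(\dd f_j/f_j)\equiv c_j^p$. For an integral Laurent series $Q(s)$, the number $\langle\dd Q\rangle_{lp}$ is divisible by $p$. Hence $\tau_p(\dd(g_0/f))\equiv0$.

It remains to treat a monomial $c\,x^iy^j$ of $u$. It contributes only if $0<i+j\leq Mp$, and then $ic$ and $jc$ are integral. If $p$ does not divide both $i$ and $j$, then $c$ is integral and the contribution is $\equiv0$. Otherwise $x^iy^j=Q^p$ for a monomial $Q$ of degree at most $M<p$, so $pc$ is integral. By \eqref{eq-cartier1}, the contribution is
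\[pc\;\tau_p(Q^{p-1}\dd Q)\equiv pc\;\tau(\dd Q)^p=0.\]
Altogether $\sum\lambda_jc_j^p\equiv0$ modulo $p$, contradicting \eqref{eq-unit}.
\end{proof}

We next construct rational models, again without assuming non-degeneracy.

\begin{prop}\label{prop-rational}
If $\theta$ is split, then $\Psi^*\theta$ is rational for some $\Psi\in\Diff(\C^2,0)$.
\end{prop}

\begin{proof}
The reduced function $f_\circ\prod h_i$ is finitely determined. It is therefore right equivalent to the product of sufficiently high jets of its factors, and we may assume that all $f_j$ and $h_i$ are polynomials. Let $\mathcal R\subset\OO$ be the ring of rational functions regular at $0$. By faithful flatness, if a linear system over $\mathcal R$ has a solution in $\OO$, then it has solutions in $\mathcal R$ that agree with it to any order.

Take a splitting as in Lemma \ref{lem-split}, with $\varphi_a=m_av_a$ for $a\geq 1$, where $v_a$ is a unit. Let $c_{ai}$ be the value of $\varphi_a$ on $h_i=0$. After clearing denominators, the conditions $m_av_a\equiv c_{ai}$ modulo $h_i$ form a linear system over $\mathcal R$ in the unknown $v_a$. Replace $v_a$ by a nearby solution $v_a'\in\mathcal R$, and add $\mu_a\log(v_a/v_a')$ to $\varphi_0$. This does not change $\theta$. So we may assume that $\varphi_1,\dots,\varphi_r$ are rational. We write $\varphi_0=g/f$ with a new $g\in\OO$.

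Near a general point of $h_i=0$, the primitive $\varphi_0+\sum\mu_a\log(\varphi_a/c_{ai})$ of $\theta$ is constant modulo $h_i^{\ell_i+1}$. Modulo this ideal, each logarithm is a polynomial in $\varphi_a$, because $\varphi_a/c_{ai}\equiv1$ modulo $h_i$. Hence
\[g/f\equiv R_i\pmod{h_i^{\ell_i+1}},\]
where $R_i$ is a rational function without pole along $h_i=0$. This is again a linear system over $\mathcal R$, now in the unknown $g$. Choose a solution $g+\delta\in\mathcal R$ with $\delta$ of high order. Then $\delta$ is divisible by $\prod h_i^{\ell_i+1}$.

For $s\in[0,1]$, put
\[\theta_s=\theta+s\,\dd(\delta/f)=\frac{h}{ff_\circ}(\omega+s\beta).\]
The form $\theta_1$ is rational, and $\beta$ is holomorphic of high order. The ideal $J$ generated by the coefficients of $\omega$ contains a power of the maximal ideal $\mm$. We may thus assume that the coefficients of $\beta$ and the function $\delta f_\circ/h$ lie in $\mm J$. The coefficients of $\omega+s\beta$ then generate $J$, with relations depending analytically on $s$. So there is an analytic family of holomorphic vector fields $X_s$, vanishing at $0$, with $(\omega+s\beta)(X_s)=-\delta f_\circ/h$.

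This says that $\theta_s(X_s)=-\delta/f$, whence $\mathcal L_{X_s}\theta_s+\partial_s\theta_s=0$. The flow $\Psi_s$ of $X_s$ therefore satisfies $\Psi_1^*\theta_1=\theta$.
\end{proof}

We can now prove Theorem \ref{thA}. The implication $(2)\Rightarrow(3)$ is Proposition \ref{prop-rational}, and $(3)\Rightarrow(1)$ is clear. Assume (1). The vectors $(\nu_j)$ for which $\sum\nu_j\dd f_j/f_j$ is trivial along $Z$ form a subspace of $\C^k$. By Theorem \ref{teo-obstruction}, it contains $\sigma(\boldsymbol\lambda)$ for every visible $\sigma$. If all poles of $\theta$ are simple, it also contains $\boldsymbol\lambda$, by \eqref{eq-theta}. By non-degeneracy it contains $\Lambda$, and Lemma \ref{lem-split} gives (2). \qed

\section{Proofs of Theorems \ref{thB} and \ref{thC}}

\begin{proof}[Proof of Theorem \ref{thB}]
Let $H$ be $H_\lambda$ or $H_\infty$, and let $\theta=\dd H/H$. If $\lambda\in\Q$, then $H_\lambda$ is a power of a meromorphic function. So $\theta$ is split and Proposition \ref{prop-rational} applies.

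In the other cases, regard $H$ as a function of $(x,\rho)$. It does not depend on $x$ when $\rho=0$ or $\rho=1$. We have $\rho=0$ on the lines $y=\pm x$ and $\rho=1$ on the line $y=0$, and $\dd\rho$ vanishes along all three. These lines are therefore contained in $Z$.

Put $\varphi_1=1-\rho+2\rho e^x$. It equals $1$ on $y=\pm x$ and $2e^x$ on $y=0$. If $\dd\varphi_1/\varphi_1$ were trivial along $Z$, some $u\in\OO$ would vanish on $y=\pm x$ and equal $x$ on $y=0$. This is impossible, since the first condition forces $\dd u(0)=0$.

Blow up the origin, with $y=xt$, so that $\rho=(1-t^2)^2$. At the points of $E=\{x=0\}$ where $\rho\neq0,1,\infty$, the pair $(x,\rho)$ is a system of coordinates.

Suppose that $\lambda\notin\Q$, and choose $\sigma$ with $\sigma(\lambda)\neq\lambda$. Put $\varphi_2=1-\rho+2\rho e^{-\lambda x}$. At a point of $E$ where $\rho=-1$, both $\varphi_1$ and $\varphi_2$ vanish, with independent differentials $\dd\rho-2\dd x$ and $\dd\rho+2\lambda\dd x$. This is a singular point with eigenvalues $1$ and $-\lambda$, so $\sigma$ is visible. Modulo $\dd\OO$ we have $\theta^\sigma=\theta+(\sigma(\lambda)-\lambda)\dd\varphi_1/\varphi_1$, which is not trivial along $Z$. We conclude by Theorem \ref{teo-obstruction}.

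For $H_\infty$ we compute
\begin{equation}\label{eq-example}
\varphi_1\theta=\rho(1-\rho)(2e^x-1)\,\dd x+\big(2e^x-1+(1-x)\varphi_1\big)\,\dd\rho.
\end{equation}
After multiplication by $x^9$, this form has coefficients in $\Z[x,y,e^x]$. At a point $q\in E$ where $\rho=-2$, we find $\pi^*\theta(q)=6\,\dd x$, while $\theta_E^\sigma=\dd\rho/(1+\rho)$ does not vanish at $q$. So every $\sigma$ is visible. Since $\theta^\sigma=\dd\varphi_1/\varphi_1$ modulo $\dd\OO$, Theorem \ref{teo-obstruction} applies again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thC}]
Near each point of $E$ we have $\pi^*\theta=S(F)\,\dd F$, where $F$ is a submersive first integral vanishing at that point and $S$ is meromorphic. At $q$, the restriction $F|_E$ has order two. As $\theta_E$ has a simple zero there, $S(0)\neq0,\infty$. Thus the automorphism $\sigma$ of the statement is visible. At the other points, $F|_E$ is a coordinate on $E$. Hence $Z$ consists of the leaves through the zeros of $\theta_E$ other than $q$. These are smooth and pairwise transverse branches. Let $z$ be their number.

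Suppose that $z\leq2$. The pull-back by $\gamma_i$ of any conjugate of $\theta$ is holomorphic, since its residue is conjugate to that of $\gamma_i^*\theta=0$. On a smooth curve or a node, functions given on the branches and vanishing at $0$ extend to an element of $\OO$. So all conjugates of $\theta$ are trivial along $Z$. By Lemma \ref{lem-split} and Proposition \ref{prop-rational}, $\F$ is algebraizable.

Conversely, suppose that $\F$ is formally algebraizable. By Theorem \ref{teo-obstruction}, some $\alpha=\theta^\sigma-\dd u$ restricts to zero on $Z$. Let $v$ be a holomorphic vector field with an isolated zero that generates $\F$. The function $\alpha(v)$ is holomorphic and vanishes on $Z$, because $v$ is tangent to the curves $f_j=0$ and to $Z$.

As there is exactly one tangency, the initial part of $v$ is a linear form times the radial vector field. In a chart $y=xt$ containing $q$, we therefore have $\pi^*v=x^2\tilde v$, where $\tilde v(q)$ is non-zero and tangent to $E$. Since $\theta_E^\sigma(q)\neq0$, the function $(\pi^*\alpha)(\tilde v)$ is a unit at $q$. Hence $\alpha(v)$ has order exactly two, and $z\leq2$.
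\end{proof}

Every rational $1$-form $\eta$ on $\mathbb P^1$ with a simple zero $q$ occurs as $\theta_E$ for a simple dicritical germ. This is a case of Klughertz's realization theorem \cite{Klughertz}, and can be seen directly. Write $\eta=\dd(z^2)$ near $q$. Glue a neighborhood of a disc, carrying the form $\dd(z^2+w)$, to a product neighborhood of the complement of a smaller disc, carrying $\eta$, by the map
\[(z,w)\mapsto\big(z\sqrt{1+w/z^2},\,zw\big).\]
The curve $w=0$ then has self-intersection $-1$ and can be blown down. For $\eta=(1-t^n)\dd t/t$ we have $\eta^\sigma=\dd t/t$, which gives the example following Theorem \ref{thC}.

\section{The real analytic case}

A real closed meromorphic $1$-form at $(\R^2,0)$ is called split, or non-degenerate, when its complexification is. The real version of Theorem \ref{thA} allows smooth changes of coordinates.

\begin{teo}
Let $\theta$ be a non-degenerate real closed meromorphic $1$-form at $(\R^2,0)$. The following are equivalent:
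\begin{enumerate}
\item after a $C^\infty$ change of coordinates, the foliation of $\theta$ is defined by a non-zero $1$-form with Nash coefficients;
\item $\theta$ is split;
\item after a real analytic change of coordinates, $\theta$ is rational.
\end{enumerate}
\end{teo}

\begin{proof}
The Taylor series of the diffeomorphism in (1) shows that the complexified foliation is formally algebraizable. So $(1)\Rightarrow(2)$ by Theorem \ref{thA}, and $(3)\Rightarrow(1)$ is clear.

For $(2)\Rightarrow(3)$ we follow the proof of Proposition \ref{prop-rational}. Choose the $f_j$ and $h_i$ so that complex conjugation of coefficients permutes them. The first change of coordinates can then be taken real, and $f$, $f_\circ$, $h$ and $\omega$ are real. If $\theta+\dd(\delta/f)$ is rational, so is the form obtained by conjugating its coefficients, and so is the average of the two. We may therefore take $\delta$ real. Replacing $X_s$ by the average of itself and its complex conjugate, we obtain a real flow.
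\end{proof}

The argument with Taylor series applies equally to Theorem \ref{thB}. In particular, the planar vector field with coefficients in $\Z[x,y,e^x]$ that is dual to $x^9$ times the form \eqref{eq-example} is not $C^\infty$ orbitally equivalent, near the origin, to any polynomial or Nash vector field.

\begin{thebibliography}{99}

\bibitem{CS} G. Calsamiglia and P. Sad. Extension of germs of holomorphic foliations. \emph{Ann. Fac. Sci. Toulouse Math.} 24 (2015), 543--561.

\bibitem{Cartier} P. Cartier. Questions de rationalit\'e des diviseurs en g\'eom\'etrie alg\'ebrique. \emph{Bull. Soc. Math. France} 86 (1958), 177--251.

\bibitem{Casale} G. Casale. Simple meromorphic functions are algebraic. \emph{Bull. Braz. Math. Soc.} 44 (2013), 309--319.

\bibitem{CLLPT} D. Cerveau, A. Lins Neto, F. Loray, J. V. Pereira and F. Touzet. Complex codimension one singular foliations and Godbillon--Vey sequences. \emph{Mosc. Math. J.} 7 (2007), 21--54.

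\bibitem{CM} D. Cerveau and J.-F. Mattei. \emph{Formes int\'egrables holomorphes singuli\`eres}. Ast\'erisque 97, 1982.

\bibitem{Druel} S. Druel. $A$-analyticity of separatrices of foliations. arXiv:2407.01105.

\bibitem{GM} Y. Genzmer and R. Mol. On the algebraicity of germs of meromorphic functions. arXiv:2302.12860.

\bibitem{GT} Y. Genzmer and L. Teyssier. Existence of non-algebraic singularities of differential equation. \emph{J. Differential Equations} 248 (2010), 1256--1267.

\bibitem{Katz} N. Katz. Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration). \emph{Invent. Math.} 18 (1972), 1--118.

\bibitem{Klughertz} M. Klughertz. \emph{Feuilletages holomorphes \`a singularit\'e isol\'ee ayant une infinit\'e de courbes int\'egrales}. Th\`ese, Toulouse, 1988.

\bibitem{MP} W. Mendson and J. V. Pereira. Codimension one foliations in positive characteristic. arXiv:2207.08957.

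\bibitem{Ramirez} V. Ram\'irez. An example of a non-algebraizable singularity. arXiv:1409.1856.

\bibitem{Suzuki} M. Suzuki. Sur les int\'egrales premi\`eres de certains feuilletages analytiques complexes. In \emph{Fonctions de plusieurs variables complexes III}, Lecture Notes in Math. 670, Springer, 1978, 53--79.

\end{thebibliography}

\end{document}
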